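\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks=true, linkcolor=purple, citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sinf}{S^{n}_\infty}
\newcommand{\rnu}{\check{\nu}}
\newcommand{\Liou}{\mathcal{L}}
\newcommand{\grid}{\mathcal{G}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Isom}{\operatorname{Isom}}
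\newcommand{\av}[1]{\left\langle #1 \right\rangle}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\title{Dimension drop for unimodular networks\\ in hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The singularity conjecture predicts that a finitely supported random walk on a
discrete group of isometries of $\HH^d$ has a hitting measure which is singular
with respect to Lebesgue measure on the sphere at infinity.

\medskip
We show that this phenomenon does not require a group. For every $d \ge 2$ and
every unimodular random network in $\HH^d$ satisfying first moment conditions,
the hitting measure has Hausdorff dimension strictly less than $d-1$. Degrees,
edge lengths and weights may be unbounded, and the walk need not be reversible.
The result applies to circle packings of unimodular hyperbolic triangulations,
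to Poisson--Voronoi tessellations of every intensity, and to percolation
clusters.

\medskip
The proof studies the geodesic current formed by the endpoints of bi-infinite
sample paths. If the hitting measure has full dimension, then this current is
a multiple of the Liouville current. On the other hand, the Liouville current
cannot be carried across a hyperplane by finitely many edges per unit area.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Gamma$ be a non-elementary discrete group of isometries of $\HH^d$, where
$d \ge 2$. Throughout the paper $n = d-1$, the sphere at infinity is $\Sinf$,
and $o \in \HH^d$ is a basepoint. A random walk generating $\Gamma$ converges to
$\Sinf$, and the law of its limit is the \emph{hitting measure}.

\medskip
Gadre, Maher, Pfaff and Uyanik \cite{gmpu} consider the case in which $\Gamma$
is the fiber subgroup of a closed fibered hyperbolic $3$-manifold. The hitting
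measure is then the image of a measure on the circle under the Cannon--Thurston
map. Although this map fills the sphere, they prove that the image measure is
singular with respect to Lebesgue measure, by comparing the time that typical
geodesics spend near a fiber. Behind their work lies the \emph{singularity
conjecture} of Guivarc'h, Kaimanovich and Ledrappier, and of Kaimanovich and
Le~Prince \cite{dkn, klp}. In the present setting, it says that the hitting
measure is singular whenever the walk has finite support, even if $\Gamma$ is a
cocompact lattice. This was recently proved for $d = 2$ by B\'enard
\cite{benard} and by Kosenko and Tiozzo \cite{kt}, and for cocompact lattices
with $d = 3$ by Bogachev \cite{bogachev}. Sakamoto \cite{sakamoto} then proved
singularity for one model without a group, the Poisson--Voronoi tessellation.

\medskip
The purpose of this paper is to prove a general law of which these singularity
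statements are instances, and to prove it in the stronger form of a drop in
dimension. We begin with the objects to which it applies.

\begin{definition}\label{def:network}
A \emph{network} $\omega = (V, c)$ in $\HH^d$ consists of a non-empty locally
finite set $V \subset \HH^d$ and a function $c \colon V \times V \to [0,\infty)$
such that, for every $x \in V$,
\[ \pi(x) := \sum_{y} c(x,y) = \sum_{y} c(y,x) \in (0, \infty). \]
An \emph{edge} is an ordered pair $(x,y)$ with $c(x,y) > 0$. We require that any
two vertices be joined by a directed path of edges. The \emph{walk} steps from
$x$ to $y$ with probability $c(x,y)/\pi(x)$, and the \emph{reversed walk} does
so with probability $c(y,x)/\pi(x)$. The network is \emph{convergent} if both
walks almost surely converge to points of $\Sinf$. The laws of the two limits,
for walks starting at $x$, are the \emph{hitting measures} $\nu_x$ and $\rnu_x$.
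\end{definition}

Simple random walk on a graph is the case in which $c$ is the adjacency matrix,
and then the two walks agree. The measure class of $\nu_x$ does not depend on
$x$. We write $\dim \nu$ for its \emph{dimension}, the least Hausdorff dimension
of a Borel set of full measure.

\medskip
The group is replaced by the usual notion of statistical homogeneity
\cite{aldous-lyons, benjamini-schramm}.

\begin{definition}\label{def:unimodular}
A random network $\omega$ with $o \in V$ is \emph{unimodular} if
\[ \EE \sum_{x \in V} f(\omega, o, x) = \EE \sum_{x \in V} f(\omega, x, o) \]
for every Borel function $f \ge 0$ which is invariant under $\Isom(\HH^d)$. We
say that
\begin{itemize}
\item $\omega$ has \emph{finite first moment} if
$\EE \sum_{y} c(o,y) \big(1 + \dist(o,y)\big) < \infty$, and
\item $\omega$ is \emph{sparse} if
$\EE \sum_{y \,:\, c(o,y) > 0} \big(1 + \dist(o,y)\big) < \infty$.
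\end{itemize}
\end{definition}

For simple random walk these two conditions coincide. They say that the degree
of the root, and the total length of the edges at the root, have finite mean.

\begin{theorem}\label{theorem:main}
Let $d \ge 2$. Suppose that $\omega$ is a unimodular random network in $\HH^d$
which is sparse, has finite first moment, and is almost surely convergent. Then
almost surely
\[ \dim \nu < d-1. \]
In particular, the hitting measure is singular with respect to Lebesgue measure.
\end{theorem}

The vertices need not have positive density in $\HH^d$, and no lower bound on
the transition probabilities is assumed. Here are three applications, whose
hypotheses are checked in Section \ref{section:examples}.

\begin{corollary}\label{cor:examples}
The hitting measure of simple random walk almost surely has dimension less than
$d-1$ for each of the following graphs.
\begin{enumerate}
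\item[(a)] A unimodular random simple one-ended plane triangulation, whose root
degree has finite second moment, and whose circle packing fills the disc. Here
$d = 2$, and the triangulation is drawn by its circle packing.
\item[(b)] The adjacency graph of the Poisson--Voronoi tessellation of $\HH^d$,
for every $d \ge 2$ and every intensity.
\item[(c)] An infinite cluster of Bernoulli bond percolation on a Cayley graph
of a cocompact lattice in $\Isom(\HH^d)$, drawn by an orbit map.
\end{enumerate}
\end{corollary}

The measure in (a) was constructed by Angel, Hutchcroft, Nachmias and Ray
\cite{ahnr}, who showed that it has full support and no atoms. In (b),
singularity is Sakamoto's theorem, and a drop in dimension was obtained for low
intensity by Carrasco, Lessa and Paquette \cite{clp}.

\medskip
Orbits of discrete groups are the special case with no randomness. The second
alternative below uses Theorem \ref{theorem:rigidity}, which is stated in the
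next subsection.

\begin{corollary}\label{cor:groups}
Let $\Gamma < \Isom(\HH^d)$ be discrete and non-elementary. Let $\mu$ be a
probability measure whose support generates $\Gamma$ as a semigroup, with
$\sum_g \mu(g) \dist(o, go) < \infty$. If $\mu$ has finite support, or if
$\Gamma$ has infinite covolume, then the hitting measure has dimension less than
$d-1$.
\end{corollary}

\begin{proof}
Choose $o$ with trivial stabilizer, and put $V = \Gamma o$ and
$c(go, gho) = \mu(h)$. This network is unimodular, because
$f(\omega, o, go) = f(\omega, g^{-1}o, o)$ for invariant $f$. It has finite
first moment, and it is convergent by \cite{maher-tiozzo}. If $\mu$ has finite
support then the network is sparse, and Theorem \ref{theorem:main} applies. If
$\Gamma$ has infinite covolume, then the Voronoi cell of $o$ is a fundamental
domain of infinite volume, and Theorem \ref{theorem:rigidity} excludes dimension
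$d-1$.
\end{proof}

In the setting of \cite{gmpu}, it follows that the Cannon--Thurston image of the
hitting measure of any such walk on the fiber group is carried by a set of
dimension less than two. This covers Lebesgue measure on the circle, which is
the hitting measure of a walk with finite first moment
\cite{lyons-sullivan, ballmann-ledrappier}.

\subsection{The geodesics determined by sample paths}\label{section:currents}

As in \cite{gmpu}, we pass from measures on the sphere to measures on geodesics.
A bi-infinite sample path has two limit points. If we count each such path once,
regardless of its time parametrization, we obtain a measure $J_\omega$ on the
space of oriented geodesics. We call it the \emph{current} of the network, and
define it precisely in Section \ref{section:current}. It is to be compared with
the \emph{Liouville current} $\Liou$, the isometry invariant measure on
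geodesics.

\medskip
The first result holds for networks of arbitrary degree. We write $C_o$ for the
Voronoi cell of the root, that is, the set of points of $\HH^d$ for which $o$ is
a nearest vertex.

\begin{theorem}\label{theorem:rigidity}
Suppose that $\omega$ is a unimodular random network in $\HH^d$ which has finite
first moment and is almost surely convergent. If $\dim \nu = d-1$ almost surely,
then there is an isometry invariant function $u(\omega) > 0$ such that
\[ J_\omega = u(\omega) \, \Liou \quad \text{almost surely,} \qquad \text{and}
\qquad \EE\big[ u(\omega) \vol(C_o) \big] < \infty . \]
\end{theorem}

So full dimension forces an exact identity, and it forces the vertices to have
positive density. The failure of positive density is what \cite{gmpu} detect for
a fiber. The second result shows that a sparse network cannot satisfy the
identity, whatever its density.

\begin{theorem}\label{theorem:walls}
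Under the hypotheses of Theorem \ref{theorem:main}, almost surely $J_\omega$ is
not a positive multiple of $\Liou$.
\end{theorem}

Theorem \ref{theorem:main} follows at once. If the invariant event
$\{\dim \nu = d-1\}$ had positive probability, then conditioning on it would
preserve all of the hypotheses, and Theorems \ref{theorem:rigidity} and
\ref{theorem:walls} would contradict each other.

\subsection{The role of the hypotheses}

Theorem \ref{theorem:main} fails if any one of sparseness, discreteness or
unimodularity is dropped.

\begin{itemize}
\item Discretizing Brownian motion gives a walk on a cocompact lattice which has
finite first moment, and whose hitting measure is Lebesgue measure
\cite{lyons-sullivan, ballmann-ledrappier}. Its vertices have infinite degree.

\item There are finitely supported walks on dense subgroups of
$\mathrm{PSL}(2,\RR)$ with absolutely continuous hitting measure
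\cite{bourgain}. Their vertex sets are not locally finite.

\item Draw the rooted binary tree in $\HH^2$, with the vertices of generation
$j$ at distance $j \log 2$ from $o$, in the directions of the midpoints of the
$2^j$ dyadic arcs. Degrees and edge lengths are bounded, and the hitting measure
from $o$ is Lebesgue measure. This network is not unimodular.
\end{itemize}

The proof gives no numerical lower bound for $d - 1 - \dim \nu$. It also uses
totally geodesic hyperplanes, and we make no claim about other symmetric spaces.

\subsection{Remarks on related work}

The term dimension drop is familiar from the theorem of Lyons, Pemantle and
Peres for Galton--Watson trees \cite{lpp}. For finitely supported symmetric
walks on hyperbolic groups, Blach\`ere, Ha\"issinsky and Mathieu \cite{bhm} show
that full dimension is equivalent to absolute continuity. Their argument uses
Ancona's inequalities, which are not available for the networks considered here.
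Theorem \ref{theorem:rigidity} takes its place. For singularity results for
groups of infinite covolume, see Kim and Zimmer \cite{kim-zimmer}, and for
Cannon--Thurston maps see also Hamenst\"adt \cite{hamenstaedt}.

\medskip
Several ideas below are borrowed. The current of a Markov operator goes back to
Kaimanovich \cite{kaimanovich}. Using geodesic currents to contradict absolute
continuity is the approach of Kosenko and Tiozzo \cite{kt}, and no priority over
\cite{benard, kt, bogachev} is claimed for the idea of testing the Liouville
current against a wall. Proposition \ref{prop:lebesgue} is an instance of the
principle that maximal entropy implies invariance
\cite{ledrappier-young, margulis-tomanov}, and its proof uses magnification of
dyadic cubes in the manner of Furstenberg \cite{furstenberg}. Lemma
\ref{lemma:span} is the usual bound on von Neumann dimension by the number of
generators, in mass transport form. The contribution of this paper is Theorem
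\ref{theorem:main} for general unimodular networks, together with a proof that
needs no estimates for Green functions or Martin kernels.

\medskip
Section \ref{section:background} collects background. Theorem
\ref{theorem:rigidity} is proved in Section \ref{section:rigidity}, Theorem
\ref{theorem:walls} in Section \ref{section:walls}, and Corollary
\ref{cor:examples} in Section \ref{section:examples}.

\section{Background}\label{section:background}

\subsection{Mass transport}

Let $X = \HH^k$ for some $k \ge 1$, where $\HH^1 = \RR$. The group
$G = \Isom(X)$ is unimodular. We normalize Haar measure so that, for all
$x \in X$ and all Borel sets $B$,
\[ \int_G \one_B(gx) \, dg = \int_G \one_B(g^{-1}x) \, dg = \vol(B). \]
Suppose that $G$ acts on a $\sigma$-finite measure space $(\Omega, m)$,
preserving $m$. An \emph{equivariant family} of measures on a Borel $G$-space
$Z$ is a measurable assignment $\omega \mapsto \Lambda_\omega$, defined on an
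invariant conull set, with $\Lambda_{g\omega} = g_* \Lambda_\omega$. All the
families we use are countable sums of families of finite measures, so Tonelli's
theorem applies to them. The following is the mass transport principle of
\cite{benjamini-schramm}.

\begin{lemma}\label{lemma:mtp}
Let $\Lambda$ be an equivariant family on $Z$, and let $p, q \colon Z \to X$ be
equivariant Borel maps. There is a number $\av{\Lambda} \in [0, \infty]$ such
that, for every Borel set $B \subset X$ of finite positive volume,
\[ \int \Lambda_\omega(p^{-1}B) \, dm = \av{\Lambda} \vol(B)
 = \int \Lambda_\omega(q^{-1}B) \, dm . \]
\end{lemma}

\begin{proof}
Let $B'$ be another such set. Substituting $(g^{-1}\omega, g^{-1}z)$ for
$(\omega, z)$ gives
\[ \iiint \one_B(p(z)) \one_{B'}(g q(z)) \, d\Lambda_\omega \, dm \, dg
 = \iiint \one_B(g^{-1}p(z)) \one_{B'}(q(z)) \, d\Lambda_\omega \, dm \, dg . \]
Integrating first in $g$, this says that
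$\vol(B') \int \Lambda_\omega(p^{-1}B) \, dm
= \vol(B) \int \Lambda_\omega(q^{-1}B') \, dm$.
The lemma follows from this identity and its special case $p = q$.
\end{proof}

We call $\av{\Lambda}$ the \emph{intensity} of $\Lambda$. The point of the lemma
is that any equivariant map to $X$ may be used to compute it.

\subsection{Invariant measures on the space of networks}

Now let $G = \Isom(\HH^d)$, and let $\Omega$ be the Borel space of all networks.
A unimodular network gives an invariant measure on $\Omega$ by the standard
inversion formula for Palm measures. This measure may be infinite, as it is for
a group of infinite covolume.

\begin{lemma}\label{lemma:palm}
For every unimodular random network, there is a $G$-invariant $\sigma$-finite
measure $m$ on $\Omega$ with the following properties.
\begin{enumerate}
\item[(1)] If $f(\omega, x) \ge 0$ is $G$-invariant, then the family
$\sum_{x \in V} f(\omega,x) \delta_x$ has intensity $\EE f(\omega, o)$.
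\item[(2)] If $F(\omega) \ge 0$ is $G$-invariant, then
$\int F \, dm = \EE[ F(\omega) \vol(C_o) ]$. In particular, an invariant set is
$m$-null if and only if it has probability zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w(\omega, x) = 1/k$ if $x$ is one of exactly $k$ vertices nearest to $o$,
and let $w(\omega,x) = 0$ otherwise, so that $\sum_x w(\omega, x) = 1$. Define
$m$ by
\[ \int F \, dm = \EE \int_G F(g\omega) \, w(g\omega, go) \, dg . \]
This gives (2), as bisectors have volume zero. For any Borel $f \ge 0$, the
function $t(\omega, y, x) = \int_G f(g\omega, gx) w(g\omega, gy) \, dg$ is
$G$-invariant. By unimodularity,
\begin{equation}\label{eq:campbell}
\int \sum_{x \in V} f(\omega, x) \, dm = \EE \sum_x t(\omega, o, x)
 = \EE \sum_y t(\omega, y, o) = \EE \int_G f(g\omega, go) \, dg .
\end{equation}
Applying \eqref{eq:campbell} to $f(\omega,x) = F(h\omega) w(h\omega, hx)$ shows
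that $m$ is invariant under $h \in G$. Applying it to $f(\omega,x)\one_B(x)$,
with $f$ invariant, gives (1). By (1), the networks with a vertex in a given
ball form a set of finite measure, so $m$ is $\sigma$-finite.
\end{proof}

From now on, $m$ is the measure given by a unimodular network which has finite
first moment and is almost surely convergent.

\subsection{The dimension of the hitting measure}

We have $\nu_x = \sum_y c(x,y) \nu_y / \pi(x)$. As any two vertices are joined
by a directed path, the measures $\nu_x$ are all bounded by constant multiples
of each other. So the lower local dimension
\[ D_\omega(\eta) = \liminf_{r \to 0} \frac{\log \nu_x(B(\eta, r))}{\log r} \]
does not depend on $x$. M\"obius maps are bi-Lipschitz, so
$D_{g\omega}(g\eta) = D_\omega(\eta)$. It is standard that $\dim \nu$ is the
essential supremum of $D_\omega$ with respect to $\nu_x$, see
\cite[Chapter 10]{falconer}.

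\begin{lemma}\label{lemma:constant}
For $m$-almost every $\omega$, we have $D_\omega = \dim \nu$ almost everywhere
with respect to $\nu_x$.
\end{lemma}

\begin{proof}
Fix a rational number $a$, and let $\phi(x) = \nu_x\{ D_\omega \ge a \}$. This
function is harmonic for the walk, so
\[ \sum_y c(x,y) \big(\phi(y) - \phi(x)\big)^2
 = \sum_y c(x,y) \phi(y)^2 - \pi(x) \phi(x)^2 . \]
Regard each term as a mass placed at $x$. The two terms on the right have the
same finite intensity, by Lemma \ref{lemma:mtp} applied to the two projections
of $\sum_{x,y} c(x,y)\phi(y)^2 \delta_{(x,y)}$. So the left side vanishes for
almost every $\omega$, and $\phi$ is constant on $V$. By L\'evy's zero-one law,
$\phi$ tends to $0$ or $1$ along almost every sample path. Hence the constant is
$0$ or $1$. As this holds for every rational $a$, the function $D_\omega$ is
almost everywhere constant.
\end{proof}

\subsection{The Liouville current}

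We identify an oriented geodesic with its pair of endpoints $(\xi, \eta)$, where
$\xi \ne \eta$. A measure $J$ on oriented geodesics has a \emph{length measure}
$L(J)$ on $\HH^d$, obtained by integrating arc length on the geodesic against
$J$. If $L(J)$ is locally finite then so is $J$, since a geodesic which meets
$B(o,R)$ has length at least one in $B(o,R+1)$.

\medskip
In both the ball model and the upper half space model, the Liouville current
$\Liou$ is a constant multiple of $|\xi - \eta|^{-2n} \, d\xi \, d\eta$. We
choose the constant so that $L(\Liou) = \vol$. For each $\xi$, stereographic
projection identifies $\Sinf \setminus \{\xi\}$ with $\RR^n$, up to a
similarity. We call any non-negative multiple of the resulting Euclidean volume
a \emph{flat measure} on $\Sinf \setminus \{\xi\}$.

\begin{lemma}\label{lemma:poisson}
Suppose that $J(d\xi, d\eta) = \theta_\xi(d\eta) \, \tau_0(d\xi)$, where each
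$\theta_\xi$ is a flat measure on $\Sinf \setminus \{\xi\}$. Suppose that $L(J)$
is locally finite. Then $L(J) = u \cdot \vol$ for a non-negative harmonic
function $u$ on $\HH^d$. If $u$ is constant, then $J = u \Liou$.
\end{lemma}

\begin{proof}
Put $\xi$ at infinity in the upper half space model, with coordinates
$(\eta, s)$. The geodesics from $\xi$, weighted by $d\eta$, have length measure
$d\eta \, ds/s = s^n \, d\vol$. The function $s^n$ is a multiple of the Poisson
kernel $P(\cdot, \xi)$, which we normalize by $P(o,\xi) = 1$. So there is a flat
measure $\lambda_\xi$ whose length measure is $P(\cdot, \xi) \vol$.

\medskip
Write $J = \lambda_\xi(d\eta) \, \tau(d\xi)$. Then $L(J)$ has density
$u = \int P(\cdot, \xi) \, \tau(d\xi)$. Local finiteness implies that $\tau$ is
finite, so $u$ is harmonic. A finite measure is determined by its Poisson
integral, so $u$ determines $\tau$, and hence $J$. Finally, $\Liou$ itself has
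this form, with $u = 1$.
\end{proof}

Let $Y \cong \HH^n$ be a totally geodesic hyperplane. It bounds two open half
spaces $H^-$ and $H^+$, which meet the sphere in open discs $D^-$ and $D^+$. We
regard $\Isom(Y)$ as the subgroup of $G$ preserving $H^-$. Orthogonal projection
identifies each of $D^-$ and $D^+$ with $Y$, equivariantly for $\Isom(Y)$.

\begin{lemma}\label{lemma:kernel}
Under these identifications, the restriction of $\Liou$ to $D^- \times D^+$ is a
positive multiple of $k(y,y') \, dy \, dy'$, where
\[ k(y,y') = \big( 2 \cosh \tfrac{1}{2} \dist(y,y') \big)^{-2n} . \]
Each function $k(\cdot, y')$ lies in $L^1(Y) \cap L^2(Y)$, and the operator $T$
on $L^2(Y)$ with kernel $k$ is injective.
\end{lemma}

\begin{proof}
Take $Y$ to be vertical in the upper half space model. Then $D^\pm$ consists of
the points $(v, \pm s)$ with $v \in \RR^{n-1}$ and $s > 0$. Such a point
projects to the point of $Y$ at height $s$ above $v$. We have
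$dy = dv \, ds / s^n$, and
\[ |v - v'|^2 + (s + s')^2 = 4 s s' \cosh^2 \tfrac12 \dist(y,y') . \]
This gives the formula for $k$. Since $k \le e^{-n \dist}$, while spheres of
radius $r$ in $Y$ have area $O(e^{(n-1)r})$, the integrability statement
follows, and $T$ is bounded.

\medskip
The Fourier transform on $Y$ converts $T$ into multiplication by the spherical
transform $\hat k(t) = \int k(y_0,y) \varphi_t(y) \, dy$, where $t$ is real, and
the Plancherel measure is absolutely continuous in $t$ \cite{helgason}. For
$n = 1$ this is the ordinary Fourier transform. The spherical functions centered
at $y_0$ are entire in $t$, and satisfy
$|\varphi_t(y)| \le e^{|\mathrm{Im}\, t| \dist(y_0,y)}$. So $\hat k$ is
holomorphic for $|\mathrm{Im}\, t| < 1$. As $\varphi_0 > 0$, we have
$\hat k(0) > 0$. Therefore $\hat k$ has only isolated real zeros, and $T$ is
injective.
\end{proof}

\section{Hitting measures of full dimension}\label{section:rigidity}

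This section proves Theorem \ref{theorem:rigidity}. The argument has three
steps.

\begin{enumerate}
\item We construct $J_\omega$, and show that its length measure has finite
intensity.
\item We fix the backward endpoint of a geodesic and magnify towards the forward
endpoint. Each magnification by a factor of two produces the same mean entropy.
Full dimension forces this entropy to be maximal, so the conditional measures of
$J_\omega$ are flat.
\item The length measure now has a harmonic density of finite intensity. Mass
transport shows that this density is constant.
\end{enumerate}

\subsection{The current of a network}\label{section:current}

Let $\PP_x$ and $\check\PP_x$ be the laws of the walk and of the reversed walk
from $x$. Using the reversed walk for negative times, define a $\sigma$-finite
measure on bi-infinite paths $(X_j)_{j \in \ZZ}$ by
\[ \QQ = \sum_{x \in V} \pi(x) \, \check\PP_x \otimes \PP_x . \]
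The set of paths with prescribed values $x_a, \dots, x_b$ at times
$a, \dots, b$ has measure $\pi(x_a) \prod_{a \le j < b} c(x_j, x_{j+1})/\pi(x_j)$.
Hence $\QQ$ is invariant under the shift.

\medskip
Restrict $\QQ$ to the paths which have distinct limits $X_{-\infty}$ and
$X_{+\infty}$ in $\Sinf$. On this set the shift acts freely, and it has a Borel
fundamental domain $\mathcal{F}$. For example, we may take the paths for which
$\dist(o, X_j)$ first attains its minimum at $j = 0$. Define
\[ J_\omega(E) = \QQ\big( \mathcal{F} \cap \{ (X_{-\infty}, X_{+\infty}) \in E \} \big). \]
Any other fundamental domain $\mathcal{F}'$ gives the same measure, as we see by
cutting $\mathcal{F}$ into its intersections with the shifts of $\mathcal{F}'$.
In particular, $J_\omega$ is an equivariant family.

\medskip
A shift invariant set is $\QQ$-null exactly when its intersection with
$\mathcal{F}$ is null. So, for any vertex $x$,
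\begin{equation}\label{eq:class}
J_\omega \text{ and } \rnu_x \otimes \nu_x
\text{ have the same null sets off the diagonal.}
\end{equation}

\begin{lemma}\label{lemma:finite}
The intensity of $L(J_\omega)$ is at most
$\EE \sum_y c(o,y) \dist(o,y)$, which is finite.
\end{lemma}

\begin{proof}
Given a path, let $\gamma$ be the geodesic joining its limit points, and let
$I_j \subset \gamma$ be the interval between the orthogonal projections of $X_j$
and $X_{j+1}$. Its length is at most $\dist(X_j, X_{j+1})$. The projections tend
to the two ends of $\gamma$, so the intervals $I_j$ cover $\gamma$.

\medskip
Let $\Lambda_\omega$ be the measure on $\HH^d \times \HH^d$ obtained by
integrating $\delta_{X_0} \otimes (\text{arc length on } I_0)$ against $\QQ$.
Its first marginal is at most $\sum_{x,y} c(x,y) \dist(x,y) \delta_x$. By shift
invariance, its second marginal is
\[ \int_{\mathcal{F}} \sum_{j \in \ZZ} (\text{arc length on } I_j) \, d\QQ
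 \ge L(J_\omega). \]
Now apply Lemmas \ref{lemma:mtp} and \ref{lemma:palm}.
\end{proof}

\subsection{The entropy of magnification}

For the rest of this section, suppose that $\dim \nu = n$ almost surely. By
Lemma \ref{lemma:constant}, the measures $\nu_x$ have no atoms, so
$J_\omega \ne 0$ by \eqref{eq:class}. By Lemma \ref{lemma:finite}, $J_\omega$ is
locally finite for almost every $\omega$.

\medskip
Choose a vertex $x$ measurably, and write $\nu = \nu_x$ and $\rnu = \rnu_x$. By
\eqref{eq:class},
\[ J_\omega(d\xi, d\eta) = \theta_\xi(d\eta) \, \rnu(d\xi), \qquad
\text{where } \theta_\xi = \Theta_\omega(\xi, \cdot) \, \nu . \]
The density $\Theta$ may be taken jointly measurable in $(\omega, \xi, \eta)$.
The space of geodesics is covered by countably many products of two open balls
with disjoint closures, and each product has finite $J_\omega$-measure. So
$\theta_\xi$ is locally finite on $\Sinf \setminus \{\xi\}$ for almost every
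$\xi$. A different choice of $x$ multiplies $\theta_\xi$ by a number depending
only on $\xi$. Ratios of $\theta_\xi$-measures are therefore determined by
$J_\omega$, for almost every $\xi$.

\begin{proposition}\label{prop:lebesgue}
For almost every $\omega$ and $\rnu$-almost every $\xi$, the measure
$\theta_\xi$ is flat.
\end{proposition}

\begin{proof}
The horospheres $h$ centered at $\xi$ form a line, with a measure $dh$ given by
signed distance. Each is a copy of Euclidean space $\RR^n$, and the geodesics
from $\xi$ identify it with $\Sinf \setminus \{\xi\}$. A \emph{grid} on $h$ is
an isometric image of the standard tiling of $\RR^n$ by unit cubes. The grids on
$h$ form a compact homogeneous space of $\Isom(\RR^n)$, with invariant
probability measure $d\grid$. Let $Z$ be the space of quadruples
$z = (\xi, \eta, h, \grid)$, with the equivariant family of measures
\[ \Lambda_\omega = J_\omega(d\xi, d\eta) \, dh \, d\grid . \]
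Let $p(z)$ be the point where the geodesic $(\xi,\eta)$ meets $h$. Then
$p_* \Lambda_\omega = L(J_\omega)$, so $0 < \av{\Lambda} < \infty$.

\medskip
Define $\sigma \colon Z \to Z$ by moving $h$ a distance $\log 2$ away from
$\xi$, and dividing every cube of $\grid$ into $2^n$ equal cubes. Moving $h$
doubles distances, so the result is a grid on the new horosphere. Subdivision
commutes with Euclidean isometries, so it respects the measures $d\grid$. Thus
$\sigma$ preserves $\Lambda_\omega$, and it commutes with $G$.

\medskip
Let $Q_j(z) \subset \Sinf \setminus \{\xi\}$ be the open cube of the $j$-th
subdivision of $\grid$ which contains $\eta$. By Fubini's theorem, for almost
every grid the faces of all subdivisions are $\theta_\xi$-null. So $Q_j(z)$ is
defined almost everywhere, and it has finite positive measure almost everywhere.
Put
\[ I(\omega, z) = \log \frac{\theta_\xi(Q_0(z))}{\theta_\xi(Q_1(z))} \ge 0 . \]
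As ratios are determined by $J_\omega$, the measures $I \Lambda_\omega$ form an
equivariant family. We compute its intensity in two ways.

\medskip
\emph{Lower bound.} Since $\sigma$ preserves $\Lambda_\omega$, the image of
$(I \circ \sigma^i) \Lambda_\omega$ under $p \circ \sigma^i$ equals the image of
$I \Lambda_\omega$ under $p$. By Lemma \ref{lemma:mtp}, these two families have
the same intensity. Since $Q_i = Q_0 \circ \sigma^i$, summing over $i < j$ gives
\begin{equation}\label{eq:telescope}
\av{I \Lambda} = \av{ \frac{1}{j}
\log \frac{\theta_\xi(Q_0)}{\theta_\xi(Q_j)} \cdot \Lambda }
\qquad \text{for all } j \ge 1 .
\end{equation}
For almost every $z$, the Besicovitch differentiation theorem shows that the
ratio $\theta_\xi(B(\eta,r)) / \nu(B(\eta,r))$ stays bounded as $r \to 0$. Also
$D_\omega(\eta) = n$, by Lemma \ref{lemma:constant} and \eqref{eq:class}. The
cube $Q_j(z)$ contains $\eta$ and has diameter $O(2^{-j})$. Hence
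\[ \liminf_{j \to \infty} \frac{1}{j}
\log \frac{\theta_\xi(Q_0)}{\theta_\xi(Q_j)} \ge n \log 2 \]
almost everywhere. Computing \eqref{eq:telescope} with the map $p$, and using
Fatou's lemma, we obtain
\begin{equation}\label{eq:lower}
\av{I \Lambda} \ge (n \log 2) \av{\Lambda} .
\end{equation}

\medskip
\emph{Upper bound.} Let $q(z) \in h$ be the center of the cube $Q_0(z)$. This
point does not change as $\eta$ varies within the cube. For a cube $Q$ of
positive measure, let
\[ \mathrm{Ent}(Q) = - \sum_{Q'} \frac{\theta_\xi(Q')}{\theta_\xi(Q)}
\log \frac{\theta_\xi(Q')}{\theta_\xi(Q)} , \]
where $Q'$ runs over the $2^n$ cubes subdividing $Q$. Then
$\mathrm{Ent}(Q) \le n \log 2$, with equality only if these cubes all have the
same measure. Let $B$ be a ball in $\HH^d$. Computing intensities with the map
$q$, and integrating first in $\eta$, we get
\begin{align*}
\av{I\Lambda} \vol(B) &= \int \sum_{Q} \theta_\xi(Q) \, \mathrm{Ent}(Q)
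\; d\grid \, dh \, d\rnu \, dm, \\
\av{\Lambda} \vol(B) &= \int \sum_{Q} \theta_\xi(Q)
\; d\grid \, dh \, d\rnu \, dm,
\end{align*}
where both sums are over the cubes of $\grid$ with center in $B$.

\medskip
As $\av{\Lambda}$ is finite and $B$ is arbitrary, comparison with
\eqref{eq:lower} shows that, for almost every $(\omega, \xi, h, \grid)$, each
cube of $\grid$ shares its mass equally among its $2^n$ subcubes. Because
$\sigma$ preserves $dh \, d\grid$, the same holds for the cubes of every
subdivision. So for almost every $(\omega,\xi)$, and almost every $(h,\grid)$,
the restriction of $\theta_\xi$ to each open cube of $\grid$ is a multiple of
Euclidean volume. Any given point lies in an open cube of almost every grid.
Thus $\theta_\xi$ has a locally constant density on $\RR^n$, and this density is
constant since $\RR^n$ is connected.
\end{proof}

\subsection{Harmonic functions of finite intensity}

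\begin{proof}[Proof of Theorem \ref{theorem:rigidity}]
By Proposition \ref{prop:lebesgue} and Lemma \ref{lemma:poisson}, for almost
every $\omega$ we have $L(J_\omega) = u_\omega \cdot \vol$, where $u_\omega$ is
a non-negative harmonic function. This family of functions is equivariant, and
it has finite intensity by Lemma \ref{lemma:finite}.

\medskip
Let $\psi(t) = t/(1+t)$, and let $A$ be the operator which averages a function
over balls of radius one. We have $A u_\omega = u_\omega$. As $\psi$ is strictly
concave,
\[ A(\psi \circ u_\omega)(z) \le \psi(u_\omega(z)), \]
with equality only if $u_\omega$ is constant on $B(z,1)$. The two sides are the
densities of the two marginals of the measure
\[ \frac{\psi(u_\omega(z'))}{\vol B(o,1)} \, \one_{\{\dist(z,z') < 1\}}
\, dz \, dz' . \]
By Lemma \ref{lemma:mtp} they have the same intensity, which is finite since
$\psi(t) \le t$. So equality holds for almost every $\omega$ and $z$. Hence
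$u_\omega$ is a constant $u(\omega)$.

\medskip
Lemma \ref{lemma:poisson} now gives $J_\omega = u(\omega) \Liou$, and
$u(\omega) > 0$ because $J_\omega \ne 0$. Finally, by Lemmas \ref{lemma:palm}
and \ref{lemma:finite},
\[ \EE[ u(\omega) \vol(C_o) ] = \int u \, dm = \av{L(J)} < \infty . \qedhere \]
\end{proof}

\section{Sparse networks and hyperplanes}\label{section:walls}

This section proves Theorem \ref{theorem:walls}. We fix a hyperplane $Y$, with
the notation of Lemma \ref{lemma:kernel}. Again there are three steps.

\begin{enumerate}
\item A path from $D^-$ to $D^+$ has a first edge which leaves $H^-$. By the
Markov property, the restriction of $J_\omega$ to $D^- \times D^+$ is a sum of
product measures, one for each crossing edge.
\item An invariant family of functions, with finitely many members per unit
volume of $Y$, cannot span $L^2(Y)$.
\item If $J_\omega$ were a multiple of $\Liou$, then the factors of the product
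measures would span $L^2(Y)$, by Lemma \ref{lemma:kernel}.
\end{enumerate}

\subsection{The first crossing}

An edge $e = (x,y)$ is a \emph{crossing edge} if $x \in H^-$ and
$y \notin H^-$. The geodesic segment $[x,y]$ then meets $Y$ in a single point
$p_e$. Define finite measures on $D^-$ and $D^+$ by
\begin{align*}
\alpha_e(E) &= c(x,y) \, \check\PP_x \big( \text{the reversed walk never leaves }
H^- \text{ and its limit lies in } E \big), \\
\beta_e(E) &= \nu_y(E).
\end{align*}
All of these objects are equivariant for $\Isom(Y)$.

\begin{lemma}\label{lemma:crossing}
On $D^- \times D^+$ we have $J_\omega = \sum_e \alpha_e \otimes \beta_e$, where
the sum is over the crossing edges. If the network is sparse, then the
$m$-integral of the number of points $p_e$ in a unit ball of $Y$, counted with
multiplicity, is finite.
\end{lemma}

\begin{proof}
A path with $X_{-\infty} \in D^-$ and $X_{+\infty} \in D^+$ lies in $H^-$ at all
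sufficiently negative times, and in $H^+$ at all sufficiently positive times.
Among such paths, a fundamental domain for the shift is therefore given by
\[ X_j \in H^- \text{ for all } j \le 0, \qquad X_1 \notin H^- . \]
Use this domain to compute $J_\omega$, and partition it according to the edge
$e = (X_0, X_1)$. By the definition of $\QQ$, the part indexed by $e$
contributes $\alpha_e \otimes \beta_e$.

\medskip
For the second statement, consider the measure
\[ \Lambda_\omega = \sum_{(x,y) \text{ an edge}}
\big( \delta_x + \text{arc length on } [x,y] \big). \]
By Lemma \ref{lemma:mtp}, we may move the mass of each term to $x$ without
changing the intensity. By Lemma \ref{lemma:palm}, the intensity is then the
expectation in the definition of sparseness, so it is finite. An edge whose
segment meets a ball $B(z,1)$ contributes at least one to
$\Lambda_\omega(B(z,2))$. Indeed, either $x \in B(z,2)$, or the segment has
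length at least one in $B(z,2)$.
\end{proof}

\subsection{Invariant families of finite intensity}

In this subsection we apply Lemma \ref{lemma:mtp} with $X = Y$.

\begin{lemma}\label{lemma:span}
Suppose that $\Isom(Y)$ acts on a probability space, preserving the measure.
Suppose that to each point of this space we assign, measurably and
equivariantly, a countable family of pairs $(p_e, a_e) \in Y \times L^2(Y)$. If
$\sum_e \delta_{p_e}$ has finite intensity $\kappa$, then with positive
probability the functions $a_e$ do not span a dense subspace of $L^2(Y)$.
\end{lemma}

\begin{proof}
Fix $R > 0$. Let $N_e \ge 1$ be the number of indices $e'$ with
$\dist(p_e, p_{e'}) < 2R$, which is almost surely finite, and put
\[ v_e = \frac{a_e \one_{B(p_e, R)}}{N_e (1 + \| a_e \|)} . \]
If exactly $l$ of the points $p_e$ lie in a ball $B(y,R)$, then each of them has
$N_e \ge l$. So for every $f \in L^2(Y)$,
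\[ \sum_e |(f, v_e)|^2 \le \sum_e \frac{1}{N_e} \int_{B(p_e,R)} |f|^2
\le \|f\|^2 . \]
Hence there is a bounded operator $W$, from $\ell^2$ of the index set to
$L^2(Y)$, which sends the basis vector $\delta_e$ to $v_e$.

\medskip
Let $U$ be the partial isometry in the polar decomposition of $W$. It is the
strong limit of $W(W^*W + \epsilon)^{-1/2}$ as $\epsilon \to 0$, so it is
measurable and equivariant. The vectors $w_e = U\delta_e$ have norm at most one.
The orthogonal projection onto the closed span of the $v_e$ is $P_R = UU^*$, so
\[ \| P_R f \|^2 = \| U^* f \|^2 = \sum_e |(f, w_e)|^2 . \]

Apply Lemma \ref{lemma:mtp} to the measure
$\sum_e \delta_{p_e} \otimes |w_e(y)|^2 \, dy$ on $Y \times Y$. Its first
marginal has intensity at most $\kappa$, so the same is true of its second
marginal. Let $B \subset Y$ be a ball, and let $f_1, \dots, f_N$ be fixed
orthonormal functions supported in $B$. By Bessel's inequality in $L^2(B)$,
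\begin{equation}\label{eq:trace}
\EE \sum_{i=1}^N \| P_R f_i \|^2
\le \EE \sum_e \int_B |w_e|^2 \le \kappa \vol(B).
\end{equation}

Now let $R \to \infty$. The range of $P_R$ contains $a_e \one_{B(p_e,R)}$, so
$P_R a_e \to a_e$ for every $e$. If the $a_e$ span a dense subspace, it follows
that $P_R f \to f$ for every $f \in L^2(Y)$. If this happened almost surely,
then \eqref{eq:trace} and dominated convergence would give
$N \le \kappa \vol(B)$. This is absurd, as $L^2(B)$ is infinite dimensional and
$N$ is arbitrary.
\end{proof}

\subsection{The current is not the Liouville current}

\begin{proof}[Proof of Theorem \ref{theorem:walls}]
Suppose that $J_\omega = u(\omega) \Liou$, with $u(\omega) > 0$, on an invariant
set of positive probability. Set $u = 0$ elsewhere. Then
$0 < \int u \, dm < \infty$, by Lemmas \ref{lemma:palm} and \ref{lemma:finite}.
So for small $\epsilon > 0$, the invariant set $\Omega_0 = \{ u \ge \epsilon \}$
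has finite positive measure. Normalize $m$ to a probability measure on
$\Omega_0$. It is preserved by $\Isom(Y)$, and by Lemma \ref{lemma:crossing} the
points $p_e$ have finite intensity in $Y$.

\medskip
Fix a typical $\omega \in \Omega_0$, and identify $D^-$ and $D^+$ with $Y$.
Discard the crossing edges for which $\alpha_e$ or $\beta_e$ is zero. By Lemmas
\ref{lemma:kernel} and \ref{lemma:crossing}, each remaining product
$\alpha_e \otimes \beta_e$ is absolutely continuous with respect to
$dy \, dy'$. Hence $\alpha_e$ and $\beta_e$ have densities $a_e \ge 0$ and
$b_e \ge 0$, and there is a constant $K = K(\omega) > 0$ such that
\begin{equation}\label{eq:sum}
K \, k(y,y') = \sum_e a_e(y) \, b_e(y') \qquad
\text{for almost every } (y,y').
\end{equation}
For each $e$, choose $y'$ such that $b_e(y') > 0$ and \eqref{eq:sum} holds for
almost every $y$. Then $a_e$ is bounded by a multiple of $k(\cdot, y')$, so
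$a_e \in L^2(Y)$.

\medskip
Suppose that $f \in L^2(Y)$ is orthogonal to every $a_e$. The terms of
\eqref{eq:sum} are non-negative, and $k(\cdot,y') |f|$ is integrable. So we may
integrate term by term, to get
\[ K \, Tf(y') = \sum_e b_e(y') \int_Y a_e(y) f(y) \, dy = 0 \]
for almost every $y'$. By Lemma \ref{lemma:kernel}, $f = 0$. Thus the functions
$a_e$ span a dense subspace of $L^2(Y)$ for almost every $\omega \in \Omega_0$.
This contradicts Lemma \ref{lemma:span}.
\end{proof}

\section{Examples}\label{section:examples}

We prove Corollary \ref{cor:examples}. In each case the walk is simple, so we
must check unimodularity, convergence, and the single moment condition
\begin{equation}\label{eq:moment}
\EE \sum_{y \sim o} \big( 1 + \dist(o,y) \big) < \infty .
\end{equation}

\subsection{Circle packings}

Let $\mathcal{T}$ be a random triangulation as in Corollary
\ref{cor:examples}(a). Its circle packing in the disc is locally finite, and is
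unique up to isometries of $\HH^2$ \cite{he-schramm, ahnr}. Draw each vertex at
the hyperbolic center of its circle, with the root at $o$. By uniqueness, an
isometry invariant function of the drawing and two of its vertices is a function
of $\mathcal{T}$ and those vertices. So the drawing is unimodular in the sense
of Definition \ref{def:unimodular}. Under the second moment assumption, the
walk converges to the circle at infinity, by \cite[Theorem 1.3]{ahnr}.

\medskip
The moment condition follows from a standard bound, which is also used in
\cite{ahnr}. Let $r(x)$ be the hyperbolic radius of the circle at $x$. Each
neighboring circle is contained in a horodisc tangent to the circle at $x$, and
so subtends an angle at most $2 \arcsin e^{-r(x)}$ at $x$. The neighbors
surround $x$, so $\deg(x) \arcsin e^{-r(x)} \ge \pi$. Hence
\[ e^{-r(x)} \ge \sin \frac{\pi}{\deg(x)} \ge \frac{2}{\deg(x)}, \]
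and $r(x) \le \log \deg(x)$. An edge $(x,y)$ has length $r(x) + r(y)$. By
unimodularity,
\[ \EE \sum_{y \sim o} \dist(o,y) = 2 \, \EE[ \deg(o) \, r(o) ]
\le 2 \, \EE[ \deg(o) \log \deg(o) ] < \infty . \]
This gives \eqref{eq:moment}.

\subsection{Poisson--Voronoi tessellations}

Let $\Pi$ be a Poisson process of intensity $\lambda > 0$ in $\HH^d$. Join two
points of $\Pi \cup \{o\}$ if their Voronoi cells share a face. This rooted
graph is unimodular, by the Mecke formula. The walk has positive speed in
$\HH^d$ \cite{bpp, paquette}. Together with \eqref{eq:moment}, this implies
convergence \cite{karlsson-margulis}.

\medskip
Suppose that $o$ and $y$ are adjacent in $\Pi \cup \{o,y\}$, and that
$r = \dist(o,y) \ge 4$. A common point of their cells is the center of an open
ball which misses $\Pi$ and has $o$ and $y$ on its boundary. This ball contains
a ball of radius $r/2$ with $o$ on its boundary. The center of the smaller ball
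is within distance one of a point in a fixed set of $O(e^{nr})$ points. So one
of $O(e^{nr})$ fixed balls of radius $r/2 - 1$ misses $\Pi$. The probability of
adjacency is therefore
\[ O\big( e^{nr} \exp( - \lambda \vol B(o, r/2 - 1) ) \big). \]
This decays faster than any exponential in $r$. Integrating over $y$ by the
Mecke formula gives \eqref{eq:moment}.

\medskip
Theorem \ref{theorem:main} thus applies to $\Pi \cup \{o\}$. Its conclusion is
an isometry invariant event, so by the Mecke formula it also holds almost surely
for $\Pi$.

\subsection{Percolation clusters}

Draw a Cayley graph of a cocompact lattice using the orbit of a point $o$ with
trivial stabilizer. The cluster of $o$, conditioned to be infinite, is
unimodular \cite{aldous-lyons}. Degrees and edge lengths are bounded, so
\eqref{eq:moment} holds. The Cayley graph is non-amenable, so the walk on an
infinite cluster has positive speed in the word metric \cite{bls}. Since the
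orbit map is a quasi-isometry, the walk has positive speed and bounded steps in
$\HH^d$, and hence converges. Theorem \ref{theorem:main} applies to the cluster
of $o$, and therefore to each of the countably many infinite clusters. This
completes the proof of Corollary \ref{cor:examples}.

\end{document}
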